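\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\def\Z{\mathbf{Z}}
\def\H{\mathrm{H}}
\def\A{\mathbf{A}}
\newcommand{\m}{\boldsymbol{\mu}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\kb}{\overline{k}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
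\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{question}[subsection]{Question}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{notation}[subsection]{Notation}
\newtheoremstyle{pgstyle}{}{}{}{}{}{.}{ }{\textbf{\thmnumber{#2}}\thmnote{ (#3)}}
\theoremstyle{pgstyle}
\newtheorem{pg}[subsection]{}

\begin{document}

\title{A Hasse principle for Azumaya algebras on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $C$ be a projective curve over a global field of characteristic $p$, and let $r$ be prime to $p$. We show that a class in $\H^2(C,\m_r)$ comes from an Azumaya algebra of degree $r$ as soon as it does so over every completion. This gives an exact formula for the index of every Brauer class of order prime to $p$ over the function field of a surface over a finite field. It also gives the Hasse principle for rational points on moduli spaces of twisted vector bundles of coprime rank and degree, when the rank is prime to $p$.
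\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The index of a Brauer class over a global field is the least common multiple of its local indices. Our subject is the corresponding problem one dimension higher.

\begin{question}\label{q-index}
Let $K$ be the function field of a surface over a finite field. How is the index of a class $\alpha\in\Br(K)$ determined by local data?
\end{question}

Local indices alone do not determine it. To obtain a local-to-global principle, one has to remember a lift of $\alpha$ to cohomology with finite coefficients.

\begin{definition}
Let $r$ be invertible on a scheme $X$. A class in $\H^2(X,\m_r)$ is \emph{effective} if it is the class of an Azumaya algebra of degree $r$, that is, if it lies in the image of the coboundary $\H^1(X,\PGL_r)\to\H^2(X,\m_r)$.
\end{definition}

Throughout, $F$ is a global field of characteristic $p>0$, and $C$ is a regular, projective, geometrically integral curve over $F$ with function field $K$. For a place $v$ of $F$ we write $C_v:=C\times_F F_v$ and denote its function field by $K_v$.

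\begin{theorem}\label{main}
Let $r$ be prime to $p$. A class in $\H^2(C,\m_r)$ is effective if and only if it is effective on $C_v$ for every place $v$ of $F$.
\end{theorem}

\subsection*{Background and earlier work}

All Brauer classes in this discussion have order prime to the characteristic. De Jong \cite{dJ} proved that $\ind\alpha=\per\alpha$ over the function field of a surface over an algebraically closed field. For surfaces over finite fields, Lieblich proved that $\ind\alpha=\per\alpha$ when $\alpha$ is everywhere unramified \cite{L08}, and that $\ind\alpha$ always divides $(\per\alpha)^2$ \cite{L15}. Over the fields $K_v$ the same bound is due to Saltman \cite{Sa}, and a local-to-global principle for the index was found by Reddy and Suresh \cite{RS}. These results leave open which value the index of a given ramified class over $K$ takes.

The stable Azumaya algebras with a given class in $\H^2(C,\m_r)$ are parametrized by a form of the moduli space of stable vector bundles with fixed determinant. When rank and degree are coprime, this is a smooth Fano variety of Picard rank one, and the conjecture of Colliot-Th\'el\`ene on the Brauer--Manin obstruction predicts that it satisfies the Hasse principle. Lieblich \cite[\S7]{L11a} and Lieblich, Parimala and Suresh \cite{LPS} deduced period-index bounds from conjectures of this kind. In rank $2$ and genus $2$ the moduli spaces are forms of an intersection of two quadrics in $\mathbf{P}^5$. For such intersections the Hasse principle over $F$ was proved, for odd $p$, by Tian \cite{Ti}.

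Very recently, Tian and Xu \cite{TX} have studied the zero-cycle version of the conjecture for rationally connected varieties over $F$. We do not use their work. Theorem \ref{main} concerns rational points and has no coprimality hypothesis, so the projective moduli spaces behind it are in general singular and carry no universal bundle.

\subsection*{Our results}

We work with twisted sheaves \cite{L08}. If $\mc{C}\to C$ is a $\m_n$-gerbe, a coherent sheaf on $\mc{C}$ is \emph{twisted} if $\m_n$ acts on it by scalar multiplication. The ranks of twisted vector bundles are the multiples of the index of the Brauer class of $\mc{C}$ over $K$. If the rank is divisible by $n$, the determinant is a line bundle on $C$. Theorem \ref{main} is the case $n=r$, $L=\mc{O}_C$ of the next statement.

\begin{theorem}\label{twisted}
Let $n\mid r$ be positive integers prime to $p$, let $\mc{C}\to C$ be a $\m_n$-gerbe, and let $L\in\Pic(C)$. Suppose that for every place $v$ there is a twisted vector bundle of rank $r$ and determinant $L$ on $\mc{C}\times_F F_v$. Then there is one on $\mc{C}$.
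\end{theorem}

\begin{notation}\label{obstruction}
Let $\alpha\in\Br(C)$ have order prime to $p$. Let $r_0(\alpha)$ be the least common multiple of $\per\alpha$ and the local indices $\ind\alpha_{K_v}$. Let $N_v\subseteq\Pic(C_v)$ be the subgroup generated by the divisors $\ind(\alpha|_x)\cdot x$, for $x$ a closed point of $C_v$, and set
\[ \Ob(\alpha):=\coker\Big[\Pic(C)\to\bigoplus_v\Pic(C_v)/N_v\Big]. \]
Represent $\alpha$ by a $\m_n$-gerbe with $n=\per\alpha$, and choose a twisted bundle $E_v$ of rank $r_0(\alpha)$ over each $F_v$. We denote by $\ob(\alpha)\in\Ob(\alpha)$ the class of $(\det E_v)_v$.
\end{notation}

\begin{theorem}\label{index}
The group $\Ob(\alpha)$ is finite and killed by $\per\alpha$, the element $\ob(\alpha)$ is independent of the choices, and
\[ \ind\alpha=r_0(\alpha)\cdot\ord(\ob(\alpha)). \]
\end{theorem}

The hypothesis $\alpha\in\Br(C)$ costs nothing. For any class of order prime to $p$ over the function field $K$ of a surface over a finite field, the subfield $F\subset K$ can be chosen so that it holds (Lemma \ref{pencil}). Thus Theorem \ref{index} answers Question \ref{q-index} for all such classes. The correction factor can be as large as $\per\alpha$ (Proposition \ref{example}).

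To prove Theorem \ref{twisted}, we extend $\mc{C}$ to a gerbe over a root stack of a model of $C$. The local bundles specialize to a bundle on the stacky curve, defined over the constant field $k$. We extend this bundle to the surface over $\kb$, and show that the extension singles out a Galois-stable component of the stack of twisted sheaves. The Lang--Weil estimates then apply.

This way of passing from $\kb$ to $k$ is Lieblich's \cite{L08,L15}. In \cite{L15} he applies it to a particular bundle of rank $\ell^2$ on the ramification divisor of a class of prime period $\ell$. The comparison of two sheaves through degeneracy curves and modifications at points is adapted from his work and from Artin and de Jong \cite{AdJ}. The new step is to start from arbitrary local solutions, of any rank and determinant, and to extend them by weak approximation.

\subsection*{Consequences for rational points}

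Suppose that $C$ is smooth of genus at least $2$, and let $M$ be the coarse moduli space of stable twisted bundles of rank $r$ and determinant $L$. Over $\overline{F}$, tensoring with the inverse of a twisted line bundle identifies $M$ with the moduli space of stable bundles of rank $r$ and a fixed determinant, whose degree $d$ is well defined modulo $r$.

\begin{corollary}\label{moduli}
Let $n,r,\mc{C},L$ be as in Theorem \ref{twisted}, and assume $\gcd(r,d)=1$. If $M(F_v)\neq\emptyset$ for all $v$, then $M(F)\ne\emptyset$.
\end{corollary}

We also find the exact obstruction to the Hasse principle for some quadrics over $K$.

\begin{corollary}\label{forms}
Assume $p\neq2$. Let $q$ be a nondegenerate quadratic form over $K$, either of dimension $5$ or of dimension $6$ and trivial signed discriminant. Let $\alpha$ be its Clifford invariant, and choose $F$ so that $\alpha\in\Br(C)$. Then $q$ is isotropic if and only if it is isotropic over every $K_v$ and $\ob(\alpha)=0$.
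\end{corollary}

\subsection*{Open questions}

The finite constant field and the tameness of our stacks are both essential to the proof, and we are unable to dispense with either.

\begin{question}
Does Theorem \ref{main} hold over number fields? Does it hold in characteristic $p$, with flat cohomology, when $p$ divides $r$?
\end{question}

\section{A descent theorem for twisted sheaves on root stacks}\label{sec-descent}

We show that a twisted bundle on a stacky surface over $\kb$ can be traded for sheaves over all large finite extensions of $k$, provided that its determinant and its restriction to the stacky curve are defined over $k$.

\begin{notation}\label{stack}
Let $k$ be a finite field of characteristic $p$. Write $k_e$ for its extension of degree $e$ and $\sigma$ for the Frobenius automorphism of $\kb/k$. Let $n\mid r$ be prime to $p$. Let $S$ be a smooth, projective, geometrically connected surface over $k$ with a very ample line bundle $\mc{O}(1)$, and let $\Delta\subset S$ be a strict normal crossings divisor. Let $\mc{S}$ be the fiber product over $S$ of the $n$th root stacks of the components of $\Delta$. Fix a $\m_n$-gerbe $\mc{X}\to\mc{S}$ and a line bundle $\mc{L}$ on $\mc{S}$. We write $\pi:\mc{X}\to S$ for the projection and $\mc{D}\subset\mc{X}$ for the reduced preimage of $\Delta$.

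The stack $\mc{X}$ is a smooth, proper, tame Deligne--Mumford stack. In particular $\pi_*$ is exact, so Serre vanishing holds on $\mc{X}$ for twists by $\mc{O}(1)$.
\end{notation}

\begin{proposition}[Descent]\label{descent}
Let $E$ be a twisted vector bundle of rank $r$ and determinant $\mc{L}$ on $\mc{X}_{\kb}$. Suppose that its restriction to $\mc{D}_{\kb}$ is the base change of a vector bundle on $\mc{D}$. Then for all $e\gg0$ there is a twisted coherent sheaf of rank $r$ and determinant $\mc{L}$ on $\mc{X}_{k_e}$.
\end{proposition}

\begin{pg}[The moduli stack]\label{facts}
Let $\mc{M}$ be the $k$-stack of twisted coherent sheaves $E$ of rank $r$ on $\mc{X}$, together with an isomorphism $\det E\simeq\mc{L}$. It is algebraic and locally of finite type, with affine stabilizers \cite{L06}. Since $\kb^\times$ is divisible, a $\kb$-point of $\mc{M}$ is determined up to isomorphism by the underlying sheaf.

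Because $r$ is invertible, the obstructions to deforming a torsion-free sheaf $E$ with fixed determinant lie in the traceless part $\Ext^2(E,E)_0$. This is Serre dual to $\Hom(E,E\otimes\omega)_0$, where $\omega$ is the canonical bundle; see \cite[\S4.5]{HL}, and \cite{L11b} for the present setting. Hence $\mc{M}$ is smooth at $E$ if $\Hom(E,E\otimes\omega)_0=0$.
\end{pg}

In the next two lemmas we work over $\kb$ and omit it from the notation. A \emph{modification of $E$ at $j$ points} is obtained as follows. Choose $j$ distinct closed points of $S\setminus\Delta$ at which $E$ is locally free, and a hyperplane in the fiber of $E$ at each. Then take the subsheaf of sections whose values lie in these hyperplanes. This does not change the rank or the determinant. The modifications of $E$ at $j$ points are parametrized by an irreducible variety.

\begin{lemma}\label{smooth}
Let $E\in\mc{M}(\kb)$ be torsion-free. For every $j\gg0$, some modification of $E$ at $j$ points is a smooth point of $\mc{M}$.
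\end{lemma}

\begin{proof}
Let $E'\subset E$ be a modification at one point $x$. A map $E'\to E'\otimes\omega$ extends uniquely across $x$ to a map $E\to E\otimes\omega$, which preserves the chosen hyperplane. Thus $\Hom(E',E'\otimes\omega)_0\subseteq\Hom(E,E\otimes\omega)_0$. If $\theta$ is a nonzero element of the larger space, then $\theta(x)$ is not a scalar for general $x$, as $r$ is invertible. Choosing a hyperplane which $\theta(x)$ does not preserve makes the inclusion strict. Repeat, and apply \ref{facts}.
\end{proof}

\begin{lemma}\label{connect}
Let $E_0,E_1\in\mc{M}(\kb)$ be vector bundles with $E_0|_{\mc{D}}\simeq E_1|_{\mc{D}}$. There exist a smooth connected curve $T$, points $t_0,t_1\in T$, and a family $\mc{F}\in\mc{M}(T)$ such that $\mc{F}_{t_i}$ is a modification of $E_i$ at finitely many points for $i=0,1$.
\end{lemma}

\begin{proof}
(1) \emph{Two degeneracy curves with the same trace on $\Delta$.} Choose an isomorphism $\iota:E_0|_{\mc{D}}\to E_1|_{\mc{D}}$. Its determinant is a unit on the reduced proper curve $\Delta$, hence locally constant. After rescaling $\iota$ on each connected component, we may assume $\det\iota=1$. Put $V:=E_0(-m)$ with $m\gg0$.

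For a general $\psi:V|_{\mc{D}}\to E_0|_{\mc{D}}$, the section $\det\psi\in\Gamma(\Delta,\mc{O}(rm))$ is nonzero at the nodes of $\Delta$ and has only simple zeros. To see this, set $\mc{A}:=\pi_*\mc{E}nd(E_0|_{\mc{D}})$. The global sections of $\mc{A}(m)$ generate its stalks at the nodes, which contain isomorphisms, and its first-order jets at all other points. Over a smooth point of $\Delta$ the stabilizer of $\mc{X}$ is a central extension of a cyclic group, hence abelian. Therefore $\mc{A}$ is there \'etale locally a product of matrix algebras, one for each character occurring in $E_0$, and $\det$ is the product of their determinants. The jets on which $\det$ vanishes to order at least two have codimension $2$, and the assertion follows by counting dimensions.

By Serre vanishing, $\psi$ and $\iota\psi$ extend to maps $\phi_0:V\to E_0$ and $\phi_1:V\to E_1$. Choose general extensions, and put
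\[ h_i:=\det\phi_i\in\Gamma(S,\mc{O}(rm)),\qquad D_i:=\{h_i=0\}. \]
Then $h_0|_\Delta=h_1|_\Delta=\det\psi$. So both curves meet $\Delta$ transversally, in the same finite set $Z$ of smooth points of $\Delta$. They are also smooth away from $\Delta$. Indeed, the maps $V\to E_i$ vanishing on $\mc{D}$ generate first-order jets there, and the jets whose determinant is singular have codimension at least $3$. It follows that $\phi_i$ has corank at most one everywhere. Hence $Q_i:=\coker\phi_i$ is a twisted line bundle on $\mc{X}\times_SD_i$. At each point of $Z$ the stabilizer acts on $Q_0$ and $Q_1$ by the same character, namely that of $\coker\psi$.

(2) \emph{Joining the cokernels.} Let $T\subseteq\A^1$ be the open set of those $t$ for which $D_t:=\{(1-t)h_0+th_1=0\}$ is a smooth curve. Each $D_t$ is connected and meets $\Delta$ transversally in $Z$. The preimages of these curves form a divisor $\mc{Y}\subset\mc{X}\times T$, smooth over $T$.

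By Tsen's theorem, after replacing $T$ by its normalization in a finite extension of $\kb(T)$, there is a twisted sheaf of rank one at the generic point of $\mc{Y}$. Since $\mc{Y}$ is regular, it extends to a twisted line bundle $\mc{Q}$ on $\mc{Y}$. Choose $t_i\in T$ lying over $i\in\A^1$.

For $z\in Z$, the character of $\mc{Q}_t$ at $z$ does not depend on $t$. Twisting by multiples of the reduced preimage of $z\times T$ changes it to any other twisted character. We may therefore assume that it is the common character of $Q_0$ and $Q_1$. All stabilizers then act trivially on $Q_i\otimes\mc{Q}_{t_i}^{-1}$, which thus descends to a line bundle $P_i$ on $D_i$. For $b\gg0$ we can write $P_i(b)\simeq\mc{O}(Z_i)$ with $Z_i\subset D_i\setminus\Delta$ reduced, so that $Q_i(-Z_i)\simeq\mc{Q}_{t_i}(-b)$. The preimage $E_i'\subset E_i$ of $Q_i(-Z_i)$ is a modification of $E_i$ at the points of $Z_i$, and it fits into an extension
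\begin{equation}\label{ext}
0\to V\to E_i'\to\mc{Q}_{t_i}(-b)\to0 .
\end{equation}

(3) \emph{Joining the extensions.} As $\mc{Q}$ is a line bundle on a Cartier divisor, the sheaf $\mc{E}xt^a(\mc{Q}(-b),V_T)$ vanishes for $a\neq1$. For $a=1$ it is $\mc{Q}^{-1}\otimes V(rm+b)|_{\mc{Y}}$. Thus
\[ \Ext^1(\mc{Q}(-b),V_T)=\Gamma\big(\mc{Y},\mc{Q}^{-1}\otimes V(rm+b)\big), \]
compatibly with restriction to fibers over $T$. Since $T$ is affine, for $b\gg0$ this group surjects onto the sum of the corresponding groups at $t_0$ and $t_1$. Hence there is an extension $\mc{F}$ of $\mc{Q}(-b)$ by $V_T$ which restricts to both extensions \eqref{ext}. It is flat over $T$, and $\det\mc{F}\simeq\det V_T\otimes\mc{O}(\mc{Y})$ is the pullback of $\mc{L}$.
\end{proof}

\begin{pg}[Proof of Proposition \ref{descent}]
Let $\mc{M}^\circ\subseteq\mc{M}$ be the smooth locus. Put $E_0:=E$ and $E_1:=\sigma^*E$. By hypothesis both have determinant $\mc{L}$, and their restrictions to $\mc{D}_{\kb}$ are isomorphic.

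For $j\gg0$, the modifications of $E_i$ at $j$ points which lie in $\mc{M}^\circ$ form a nonempty irreducible family, by Lemma \ref{smooth}. They therefore lie in a single connected component $\mc{N}_j(E_i)$ of $\mc{M}^\circ_{\kb}$. By construction, $\sigma^*\mc{N}_j(E_0)=\mc{N}_j(E_1)$.

Take $\mc{F}$ as in Lemma \ref{connect}, and say that $\mc{F}_{t_i}$ is a modification of $E_i$ at $j_i$ points. The modifications at $j$ points of all the sheaves $\mc{F}_t$ are parametrized by an irreducible variety, fibered in products of projective spaces over an open subset of $T\times S_{\kb}^j$. For $j\gg0$, its fibers over $t_0$ and $t_1$ both contain smooth points of $\mc{M}$, again by Lemma \ref{smooth}. These are modifications of $E_i$ at $j+j_i$ points. Hence
\[ \mc{N}_{j+j_0}(E_0)=\mc{N}_{j+j_1}(E_1). \]

We have $j_0=j_1$. Indeed, let $W$ be a nonzero twisted vector bundle on $\mc{X}$, for instance the reflexive hull of a twisted sheaf of positive rank. The function $\chi(W^\vee\otimes-)$ is locally constant on $\mc{M}$ and takes the same value at $E_0$ and $E_1$. Each modification at a point lowers it by the rank of $W$.

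So $\mc{N}_{j+j_0}(E_0)$ is stable under $\sigma$, and it descends to a smooth, geometrically connected open substack of $\mc{M}$. A reduced stack of finite type with affine stabilizers has a dense open substack of the form $[R/\mathrm{GL}_N]$, with $R$ an algebraic space \cite[\S3.5]{Kr}. Applying this to a nonempty quasi-compact open part of our component, we obtain $R\to\mc{M}$ with $R$ smooth and geometrically connected. By the Lang--Weil estimates, a dense open subscheme of $R$ has $k_e$-points for all $e\gg0$. \qed
\end{pg}

\section{Proofs of the main theorems}\label{sec-proofs}

We begin with two lemmas valid over any base field. In them, $\mc{C}\to C$ is a $\m_n$-gerbe with Brauer class $\alpha$, and $\mc{O}(1)$ is an ample line bundle on $C$.

\begin{lemma}\label{coset}
Let $N\subseteq\Pic(C)$ be generated by the divisors $\ind(\alpha|_x)\cdot x$. Let $E$ be a twisted coherent sheaf whose rank $s$ is a positive multiple of $n$. Then the set of determinants of twisted vector bundles of rank $s$ is the coset $\det E+N$.
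\end{lemma}

\begin{proof}
The simple twisted sheaf supported at $x$ has determinant $\mc{O}(\ind(\alpha|_x)\cdot x)$. So twisted torsion sheaves have determinant in $N$, and we may assume that $E$ is a vector bundle. Two twisted bundles of the same rank are generically isomorphic, since their generic fibers correspond to modules of the same dimension over a central simple algebra. They have a common subsheaf with torsion quotients, so their determinants agree modulo $N$.

Conversely, passing to the kernel of a surjection onto the simple sheaf at $x$ subtracts $\ind(\alpha|_x)\cdot x$ from the determinant. Twisting by $\mc{O}(x)$ adds $s\cdot x$, and $\ind(\alpha|_x)$ divides $s$. These two operations reach the whole coset.
\end{proof}

\begin{lemma}\label{general}
Suppose that the base field is infinite, and let $E,V$ be twisted bundles of the same positive rank. For $m\gg0$ there is an injection $E\to V(m)$ whose determinant has nonempty \'etale zero scheme $Z$. Its cokernel is a twisted line bundle over $Z$.
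\end{lemma}

\begin{proof}
The condition is open in $\Hom(E,V(m))$, so we may pass to the algebraic closure. For $m\gg0$, global maps generate the fibers at the finitely many singular points of $C$, and first-order jets at the smooth points. Jets of matrices whose determinant vanishes to order at least two have codimension $2$. So a general map is invertible at the singular points, and its determinant has simple zeros.
\end{proof}

We now assume the hypotheses of Theorem \ref{twisted}. Let $k$ be the constant field of $F$, let $B$ be the smooth projective curve with function field $F$, and put $F':=\kb F$. By a \emph{pair} we mean a twisted bundle of rank $r$ together with an isomorphism of its determinant with $L$.

\begin{lemma}[Weak approximation]\label{approx}
Let $\Sigma'$ be a finite set of places of $F'$. For each $w\in\Sigma'$, let $E_w$ be a pair over the completion $F'_w$. Then there is a family of pairs over an $F'$-variety $H$ such that each $E_w$ is the fiber at a point of $H(F'_w)$, and $H(F')$ is dense in $\prod_{w\in\Sigma'}H(F'_w)$.
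\end{lemma}

\begin{proof}
The field $F'(C)$ is the function field of a surface over $\kb$. By de Jong's theorem \cite{dJ}, the index of $\alpha$ over it divides $n$. Hence there is a twisted bundle $V$ of rank $r$ over $F'$. Fix $m\gg0$. In the affine space $\Hom(L,\det(V(m)))$, let $U$ be the open set of those $h$ whose zero scheme $Z_h$ is finite \'etale. Let $H\to U$ parametrize the invertible quotients $Q$ of $V(m)|_{Z_h}$.

The kernel of $V(m)\to Q$ is a twisted bundle, and $h$ identifies its determinant with $L$. This gives a family of pairs over $H$, and Lemma \ref{general} shows that each $E_w$ occurs in it.

The morphism $H\to U$ is the Weil restriction of a Severi--Brauer scheme along a finite \'etale morphism, so it is smooth. By Tsen's theorem, its fiber over an $F'$-point is a product of Weil restrictions of projective spaces, and so satisfies weak approximation. Now take nonempty open subsets of the $H(F'_w)$. Their images in $U(F'_w)$ are open, so they contain a common point of $U(F')$. Weak approximation in the fiber over that point finishes the proof.
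\end{proof}

\begin{pg}[Passage to a root stack]\label{model}
Choose a regular projective model $S\to B$ of $C$. Choose a finite set $\Sigma$ of closed points of $B$ such that, over $B\setminus\Sigma$, the gerbe extends and the fibers are geometrically integral. After blowing up, we may assume that the reduced union $\Delta$ of the fibers over $\Sigma$ has strict normal crossings. Let $\mc{S}$ be the root stack of Notation \ref{stack}.

The class $\alpha$ extends to an $n$-torsion Brauer class on $\mc{S}$. In codimension one this is \cite[3.2.1]{L11a}, and purity does the rest, as in \cite[proof of Theorem 3.5]{KLS}. Lift the extension to $\H^2(\mc{S},\m_n)$. On $C$ the lift differs from $[\mc{C}]$ by the Kummer class of a line bundle, and that line bundle extends to $S$. Thus $\mc{C}$ is the generic fiber of a $\m_n$-gerbe $\mc{X}\to\mc{S}$.

For $v\in\Sigma$, let $O_v\subset F_v$ be the ring of integers and let $E_v$ be a pair over $F_v$. Extend it to a reflexive twisted sheaf $\mc{E}_v$ on $\mc{X}\times_B\Spec O_v$. This stack is regular of dimension two, so $\mc{E}_v$ is locally free.

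Let $\mc{L}_0$ be an extension of $L$ to $S$. The isomorphism $\det E_v\simeq L$ extends to an isomorphism $\det\mc{E}_v\simeq\mc{L}_0(W_v)$, where $W_v$ is a divisor on $\mc{S}$ supported over $v$. Set $\mc{L}:=\mc{L}_0(\sum_{v\in\Sigma} W_v)$, so that every $\mc{E}_v$ has determinant $\mc{L}$. The restrictions of the $\mc{E}_v$ to the reduced special fibers form a twisted bundle $G$ on $\mc{D}$.
\end{pg}

\begin{proposition}\label{lift}
There is a twisted vector bundle on $\mc{X}_{\kb}$ of rank $r$ and determinant $\mc{L}$ whose restriction to $\mc{D}_{\kb}$ is isomorphic to $G_{\kb}$.
\end{proposition}

\begin{proof}
Let $\Sigma'$ be the set of places of $F'$ above $\Sigma$. For $w\in\Sigma'$ above $v$, let $O_w$ be the ring of integers of $F'_w$ and let $\mc{E}_w$ be the base change of $\mc{E}_v$ to $O_w$. Apply Lemma \ref{approx} to the generic fibers of the $\mc{E}_w$. We obtain a variety $H$ and points $h_w\in H(F'_w)$.

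We claim that the pair attached to any point of $H(F'_w)$ near $h_w$ extends over $O_w$, with determinant $\mc{L}$ and with the same special fiber as $\mc{E}_w$. Let $\mc{B}$ be the algebraic $O_w$-stack of twisted bundles of rank $r$ on $\mc{X}\times_B\Spec O_w$ with determinant identified with $\mc{L}$. Since $O_w$ is strictly henselian, there are an affine scheme $Y$, a smooth morphism $Y\to\mc{B}$, and a point $y\in Y(O_w)$ lifting $\mc{E}_w$. The points of $Y(O_w)$ with the same reduction as $y$ form an open subset $\Omega\subseteq Y(F'_w)$. The scheme $Y\times_{\mc{B}}H_{F'_w}$ is smooth over $H_{F'_w}$ and has a rational point above $(y,h_w)$. So its rational points lying over $\Omega$ project onto an open neighborhood of $h_w$. This proves the claim.

Choose a point of $H(F')$ in all these neighborhoods. Glue the corresponding pair to its extensions over the rings $O_w$ \cite{BL}, and extend reflexively over the rest of $B_{\kb}$. We get a twisted bundle on $\mc{X}_{\kb}$ that restricts to $G_{\kb}$. Its determinant is $\mc{L}(\sum a_bS_b)$, a finite sum over fibers $S_b$ with $b\notin\Sigma'$.

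It remains to remove these fibers. Each $S_b$ is integral. By Tsen's theorem, any twisted bundle of rank $r$ has a quotient which is torsion-free of rank one over $S_b$. The kernel is a vector bundle, and passing to it lowers $a_b$ by $1$. Twisting by $\mc{O}(S_b)$ raises $a_b$ by $r$. Neither operation changes the bundle near $\mc{D}_{\kb}$, so we can make all $a_b$ zero.
\end{proof}

\begin{pg}[Proof of Theorems \ref{twisted} and \ref{main}]
Apply Proposition \ref{descent} to the bundle of Proposition \ref{lift}, and restrict to generic fibers. By Lemma \ref{coset}, for all $e\gg0$ there is a twisted bundle of rank $r$ and determinant $L$ over $k_eF$. Its pushforward $V_e$ to $\mc{C}$ has rank $er$. Its determinant is $L^{\otimes e}$, since this holds after extending scalars to $k_eF$.

The index of $\alpha$ divides $er$ and $(e+1)r$, so it divides $r$. Hence $\mc{C}$ carries a twisted bundle $E$ of rank $r$. By Lemma \ref{coset} applied to $E\oplus V_e$ and $V_{e+1}$, we have $L\in\det E+N$. The same lemma now gives a twisted bundle of rank $r$ and determinant $L$. This proves Theorem \ref{twisted}.

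The gerbe of liftings of a $\PGL_r$-torsor to $\SL_r$ carries a twisted bundle of rank $r$ and trivial determinant. Conversely, such a bundle on a $\m_r$-gerbe identifies the gerbe with that of its projectivization. So Theorem \ref{main} is the case $n=r$, $L=\mc{O}_C$. \qed
\end{pg}

\begin{pg}[Proof of Theorem \ref{index}]
Write $n=\per\alpha$ and $r_0=r_0(\alpha)$. For almost all $v$, the class $\alpha$ extends to a proper model of $C_v$ over $O_v$. Then each $\alpha|_x$ comes from the Brauer group of the ring of integers of $\kappa(x)$, which is zero, and so $N_v=\Pic(C_v)$. For every $v$ we have $n\Pic(C_v)\subseteq N_v$, because period and index agree over local fields. The group $\Pic(C_v)/n$ embeds in the finite group $\H^2(C_v,\m_n)$. Hence $\Ob(\alpha)$ is finite and killed by $n$.

By Lemma \ref{coset}, $\ob(\alpha)$ does not depend on the $E_v$. A different choice of gerbe changes all the determinants by one line bundle on $C$, so $\ob(\alpha)$ does not depend on this choice either.

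Let $j\geq1$ be prime to $p$. By Lemma \ref{coset}, the determinants of twisted bundles of rank $jr_0$ over $F_v$ form the coset $j\det E_v+N_v$. Thus $j\cdot\ob(\alpha)=0$ if and only if some $L\in\Pic(C)$ is such a determinant for every $v$. By Theorem \ref{twisted}, this holds if and only if $\ind\alpha$ divides $jr_0$. Since $r_0$ divides $\ind\alpha$, and both $\ind\alpha$ and the order of $\ob(\alpha)$ are prime to $p$, the formula follows. \qed
\end{pg}

Finally, we check that every tame class falls under Theorem \ref{index}.

\begin{lemma}\label{pencil}
Let $K$ be the function field of a surface over a finite field $k$, and let $\alpha\in\Br(K)$ have order prime to $p$. There are a global field $F\subset K$ and a regular, projective, geometrically integral curve $C$ over $F$ with function field $K$ such that $\alpha\in\Br(C)$.
\end{lemma}

\begin{proof}
Choose a smooth projective model $S$ and a nonempty strict normal crossings divisor $\Delta=\bigcup\Delta_i$ outside which $\alpha$ is unramified. By Chebotarev's theorem, each $\Delta_i$ has a closed point $P_i$, on no other component, which splits completely in the cyclic cover defined by the residue of $\alpha$. By purity, $\alpha$ extends over the henselization of $S$ at $P_i$.

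Line bundles of multidegree zero on $\Delta$ are torsion, because $k$ is finite. So for $m$ sufficiently divisible, $\mc{O}(m)|_\Delta$ has a section vanishing only at the $P_i$. For $m$ also large, this section lifts to $h\in\Gamma(S,\mc{O}(m))$, and there is a nonzero $g\in\Gamma(S,\mc{O}(m))$ vanishing on $\Delta$. Put $t:=g/h$, and let $F$ be the algebraic closure of $k(t)$ in $K$. Since $F$ is algebraically closed in $K$ and $[F:F^p]=p$, the extension $K/F$ is regular, by a theorem of Mac Lane. Its regular projective model $C$ is therefore geometrically integral.

Let $w$ be a discrete valuation of $K$ at which $\alpha$ ramifies. Its center on $S$ lies on $\Delta$ and is not one of the $P_i$. Thus $w(t)>0$. The valuations given by closed points of $C$ are trivial on $F$, so $\alpha$ is unramified at all of them.
\end{proof}

\section{Brauer classes with nonzero obstruction}\label{sec-example}

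On an elliptic curve, the index of a Brauer class is the index of a curve of genus one. That case has been studied through the period-index obstruction of O'Neil \cite{ON}, and the known examples show that the factor $\ord(\ob(\alpha))$ cannot be omitted.

\begin{proposition}\label{example}
Let $C$ be an elliptic curve over $F$, and let $n$ be prime to $p$. There is a class $\alpha\in\Br(C)$ with $\per\alpha=r_0(\alpha)=\ord(\ob(\alpha))=n$.
\end{proposition}

\begin{proof}
Clark and Sharif \cite{CS} proved that there is a $C$-torsor $Y$ of period $n$ and index $n^2$. Let $\alpha$ be the obstruction to the existence of a Poincar\'e bundle on $Y\times C$, where $C=\Pic^0_{Y/F}$. Up to sign, $\alpha$ corresponds to $Y$ under the isomorphism between $\H^1(F,C)$ and the group of Brauer classes on $C$ that vanish at the origin. So $\per\alpha=n$.

The twisted Poincar\'e bundle gives an equivalence between the derived category of $Y$ and that of $\alpha$-twisted sheaves on $C$ (see \cite{AKW}). It takes Euler characteristics to ranks. The Euler characteristics of sheaves on $Y$ generate $(\ind Y)\Z$, so $\ind\alpha=\ind Y=n^2$.

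The same argument applies over $F_v$, where the period and index of a genus one curve agree \cite{Li,Mi}. Thus all local indices of $\alpha$ divide $n$, and $r_0(\alpha)=n$. Now apply Theorem \ref{index}.
\end{proof}

\begin{remark}
At the other extreme, if $\alpha$ vanishes on every $C_v$, then $\Ob(\alpha)=0$ and Theorem \ref{index} returns Lieblich's equality $\ind\alpha=\per\alpha$.
\end{remark}

\section{Applications to rational points on moduli spaces and quadrics}\label{sec-applications}

To deduce Corollary \ref{moduli} we need to make the bundle of Theorem \ref{twisted} stable.

\begin{lemma}\label{stable}
Suppose that $C$ is smooth of genus at least $2$. If $\mc{C}$ carries a twisted bundle $E$ of rank $r$ and determinant $L$, then it carries a geometrically stable one.
\end{lemma}

\begin{proof}
By Lemma \ref{general} with $V=E$, there is a closed point $x\in C$ such that $\kappa(x)/F$ is separable and $\alpha|_x=0$. Write $\widehat{\mc{O}}_{C,x}=\kappa(x)[[t]]$. Over this ring, $E$ is a sum of $r$ copies of a twisted line bundle. Hence for any $F$-algebra $R$ and any $g\in\SL_r\big((\kappa(x)\otimes_FR)[t^{\pm1}]\big)$, regluing $E_R$ along $x$ by $g$ gives a twisted bundle $E_g$ of determinant $L$ \cite{BL}.

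Over $\overline{F}$ there is a stable twisted bundle of rank $r$ and determinant $L$. On the affine curve $(C\setminus x)_{\overline{F}}$ it is isomorphic to $E$, compatibly with determinants. It is therefore obtained by regluing with one element of $\SL_r(\overline{F}((t)))$ at each point above $x$. These elements are products of elementary matrices, and truncating the entries at high order does not change the resulting lattices. So our stable bundle is $E_g$, where $g$ is a product of elementary matrices with entries in $(\kappa(x)\otimes_F\overline{F})[t^{\pm1}]$.

Letting the finitely many coefficients of these entries vary gives a family over an affine space defined over $F$. Its stable locus is open and nonempty, and so has an $F$-point.
\end{proof}

\begin{pg}[Proof of Corollary \ref{moduli}]
Pushing $\mc{C}$ out along $\m_n\subseteq\m_r$, we may assume $n=r$. The stack of stable pairs is a $\m_r$-gerbe over $M$; let $\beta\in\Br(M)[r]$ be its Brauer class. A point of $M$ with values in a field comes from a twisted bundle of determinant $L$ exactly when $\beta$ vanishes at it.

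Since $\gcd(r,d)=1$, the variety $M_{\overline{F}}$ is smooth and projective, carries a universal bundle, and has Picard group $\Z$ (see \cite{Ho} for positive characteristic). As $r$ is prime to $p$, the class $\beta$ vanishes already over the separable closure of $F$. By the Hochschild--Serre spectral sequence, it comes from a class $\gamma\in\Br(F)$. The map $\Br(F)\to\Br(M)$ is injective because $M$ has points everywhere locally. So $\gamma\in\Br(F)[r]=\H^2(F,\m_r)$.

Adding a class from $\H^2(F,\m_r)$ to $[\mc{C}]$ leaves $M$ unchanged and shifts $\beta$ by that class, up to sign. We may therefore assume $\beta=0$. The local points of $M$ then come from twisted bundles of determinant $L$. Theorem \ref{twisted} and Lemma \ref{stable} give a point of $M(F)$. \qed
\end{pg}

\begin{pg}[Proof of Corollary \ref{forms}]
Over any field over which $q$ is isotropic, $\alpha$ has index at most $2$. We may assume that $q$ is isotropic over every $K_v$, so that $r_0(\alpha)=\per\alpha$. By Theorem \ref{index}, we then have $\ob(\alpha)=0$ if and only if $\ind\alpha\leq2$. It remains to show that $\ind\alpha\leq2$ makes $q$ isotropic. In dimension $6$ this is Albert's theorem on biquaternion algebras.

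In dimension $5$, let $q'$ be the ternary form with the same signed discriminant as $q$ and with even Clifford algebra of class $\alpha$. By Merkurjev's theorem, the Witt class $q-q'$ lies in $I^3K$. Ternary forms are classified by these two invariants, so $q-q'$ vanishes over every $K_v$.

The field $K$ is $C_3$, so $I^4K=0$. By the theorem of Merkurjev--Suslin and Rost, the Arason invariant therefore embeds $I^3K$ in $\H^3(K,\Z/2)$. Kato \cite{Ka} proved that $\H^3(K,\Z/2)\to\prod_v\H^3(K_v,\Z/2)$ is injective; see also \cite[Theorem 0.1]{Ja}. Hence $q$ is Witt equivalent to $q'$, and so it is isotropic. \qed
\end{pg}

\begin{thebibliography}{AKW}

\bibitem[AKW]{AKW} B. Antieau, D. Krashen and M. Ward, \emph{Derived categories of torsors for abelian schemes}, Adv. Math. 306 (2017).

\bibitem[AdJ]{AdJ} M. Artin and A. J. de Jong, \emph{Stable orders over surfaces}, unpublished manuscript.

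\bibitem[BL]{BL} A. Beauville and Y. Laszlo, \emph{Un lemme de descente}, C. R. Acad. Sci. Paris 320 (1995).

\bibitem[CS]{CS} P. L. Clark and S. Sharif, \emph{Period, index and potential Sha}, Algebra Number Theory 4 (2010).

\bibitem[dJ]{dJ} A. J. de Jong, \emph{The period-index problem for the Brauer group of an algebraic surface}, Duke Math. J. 123 (2004).

\bibitem[Ho]{Ho} N. Hoffmann, \emph{The Picard group of a coarse moduli space of vector bundles in positive characteristic}, Cent. Eur. J. Math. 10 (2012).

\bibitem[HL]{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem[Ja]{Ja} U. Jannsen, \emph{Hasse principles for higher-dimensional fields}, Ann. of Math. 183 (2016).

\bibitem[Ka]{Ka} K. Kato, \emph{A Hasse principle for two dimensional global fields}, J. Reine Angew. Math. 366 (1986).

\bibitem[KLS]{KLS} D. Krashen, M. Lieblich and M. Shin, \emph{Brauertsch fields}, arXiv preprint, 2023.

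\bibitem[Kr]{Kr} A. Kresch, \emph{Cycle groups for Artin stacks}, Invent. Math. 138 (1999).

\bibitem[Li]{Li} S. Lichtenbaum, \emph{The period-index problem for elliptic curves}, Amer. J. Math. 90 (1968).

\bibitem[L06]{L06} M. Lieblich, \emph{Remarks on the stack of coherent algebras}, Int. Math. Res. Not. (2006).

\bibitem[L08]{L08} M. Lieblich, \emph{Twisted sheaves and the period-index problem}, Compos. Math. 144 (2008).

\bibitem[L11a]{L11a} M. Lieblich, \emph{Period and index in the Brauer group of an arithmetic surface}, with an appendix by D. Krashen, J. Reine Angew. Math. 659 (2011).

\bibitem[L11b]{L11b} M. Lieblich, \emph{Moduli of twisted orbifold sheaves}, Adv. Math. 226 (2011).

\bibitem[L15]{L15} M. Lieblich, \emph{The period-index problem for fields of transcendence degree 2}, Ann. of Math. 182 (2015).

\bibitem[LPS]{LPS} M. Lieblich, R. Parimala and V. Suresh, \emph{Colliot-Th\'el\`ene's conjecture and finiteness of $u$-invariants}, Math. Ann. 360 (2014).

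\bibitem[Mi]{Mi} J. S. Milne, \emph{Weil--Ch\^atelet groups over local fields}, Ann. Sci. \'Ecole Norm. Sup. 3 (1970); addendum, ibid. 5 (1972).

\bibitem[ON]{ON} C. O'Neil, \emph{The period-index obstruction for elliptic curves}, J. Number Theory 95 (2002).

\bibitem[RS]{RS} B. S. Reddy and V. Suresh, \emph{Admissibility of groups over function fields of $p$-adic curves}, Adv. Math. 237 (2013).

\bibitem[Sa]{Sa} D. J. Saltman, \emph{Division algebras over $p$-adic curves}, J. Ramanujan Math. Soc. 12 (1997); correction, ibid. 13 (1998).

\bibitem[Ti]{Ti} Z. Tian, \emph{Hasse principle for three classes of varieties over global function fields}, Duke Math. J. 166 (2017).

\bibitem[TX]{TX} Z. Tian and Z. Xu, \emph{Integral Tate conjecture for one-cycles and local-global principle for rationally connected varieties}, arXiv:2612.03876.

\end{thebibliography}

\end{document}
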